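\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsthm}
\usepackage[centertags]{amsmath}

\newtheorem{teo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{lema}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Tw}{\mathcal{T}}
\newcommand{\Diff}{\operatorname{Diff}^1(M)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CR}{\operatorname{CR}}

\title[Generic homoclinic classes with interior]{Generic homoclinic classes with interior are the whole manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bi-Lyapunov stable homoclinic class of a $C^1$-generic diffeomorphism of a closed connected manifold is the whole manifold. Nothing is assumed about the dimension or about the dominated splitting of the class. It follows that a $C^1$-generic diffeomorphism whose nonwandering set has nonempty interior is transitive, as conjectured by Abdenur, Bonatti and D\'iaz.
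\end{abstract}

\maketitle

\section{Introduction}

By the work of Bonatti and Crovisier \cite{BC}, the nonwandering set of a $C^1$-generic diffeomorphism splits into chain recurrence classes, and those which contain periodic points are homoclinic classes. Isolated classes are fairly well understood (see \cite[Chapter 10]{BDV}). A class accumulated by other classes is much harder to study, because a perturbation may push the orbits one works with out of it.

A basic question is whether such a class can contain an open set without being the whole manifold. The known partial answers go through some form of hyperbolicity of the class. In this paper we show that the answer is always negative, by an argument in which the class is not required to have any hyperbolicity.

\subsection{Definitions and statement of results}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, and $\Diff$ is the space of its $C^1$ diffeomorphisms with the $C^1$ topology. A statement holds for \emph{generic} $f$ if it holds on a residual subset of $\Diff$.

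We write $\Omega(f)$ for the nonwandering set. The \emph{chain recurrent set} $\CR(f)$ consists of the points which lie on a closed $\eps$-pseudo-orbit for every $\eps>0$. The \emph{homoclinic class} of a hyperbolic periodic orbit $P$ is the closure of the set of transverse intersections of $W^s(P)$ and $W^u(P)$. It is a transitive set. The following conjecture was stated in \cite{ABD}.

\begin{conj}[Abdenur--Bonatti--D\'iaz]\label{conj}
If $f$ is generic and $\Omega(f)$ has nonempty interior, then $f$ is transitive.
\end{conj}

A compact invariant set $H$ is \emph{Lyapunov stable} if each neighborhood of $H$ contains all the forward iterates of some smaller neighborhood. It is \emph{bi-Lyapunov stable} if this holds for both $f$ and $f^{-1}$. Generic homoclinic classes with nonempty interior are bi-Lyapunov stable \cite{ABD}. So the conjecture follows from a positive answer to a broader question (\cite[Probl\`eme 1]{BC}, \cite[Question 1]{Po}): is every bi-Lyapunov stable homoclinic class of a generic diffeomorphism equal to $M$?

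The conjecture was proved in \cite{ABD} for isolated classes and for classes with both a uniformly contracted and a uniformly expanded bundle, and in \cite{ABCD} for surfaces. Potrie and Sambarino \cite{PS} showed that if a generic class with interior has a dominated splitting $E\oplus F$ with $\dim F=1$, then $F$ is uniformly expanded. They deduced the conjecture when both extremal bundles are one-dimensional.

Potrie \cite{Po} extended these results to bi-Lyapunov stable homoclinic classes. He proved that such classes have a dominated splitting and that, in dimension three, they have nonempty interior. He also answered the broader question on surfaces and, using \cite{Y}, far from homoclinic tangencies. Wang \cite{Wa} showed that a generic diffeomorphism with such a class is either Anosov or approximated by heterodimensional cycles. To our knowledge both problems have remained open in every dimension $d\geq 3$; see \cite{CM} for a recent account of the conjecture.

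Our main result settles them.

\begin{teo}\label{main}
If $f\in\Diff$ is generic, then every bi-Lyapunov stable homoclinic class of $f$ is equal to $M$. In particular, so is every homoclinic class with nonempty interior.
\end{teo}

The statement cannot be extended to all chain recurrence classes. In dimension at least three there are locally generic diffeomorphisms with proper bi-Lyapunov stable classes that contain no periodic points \cite{BD}.

We shall deduce Theorem \ref{main} from the following fact about invariant manifolds.

\begin{teo}\label{manifolds}
Let $d\geq 3$ and let $f\in\Diff$ be generic. If $P$ and $Q$ are hyperbolic periodic orbits of $f$, possibly equal, such that $\overline{W^s(P)}=\overline{W^u(Q)}$, then this set is $M$.
\end{teo}

Here are three consequences. Their proofs use the known generic properties collected in Theorem \ref{generic} below.

\begin{cor}\label{cor1}
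For generic $f$, either $\Omega(f)=\CR(f)$ is nowhere dense, or $M$ is a homoclinic class and $f$ is topologically mixing. In particular, Conjecture \ref{conj} is true.
\end{cor}

\begin{proof}
If $\Omega(f)$ has interior, then so does some homoclinic class, by a1). This class is $M$ by Theorem \ref{main}, and $f$ is mixing by a3).
\end{proof}

An invariant splitting $T_HM=E_1\oplus\dots\oplus E_k$ is \emph{dominated} if there is $n\geq1$ such that $\|Df^nu\|\leq\frac12\|Df^nv\|$ for all $x\in H$, all $i<j$ and all unit vectors $u\in E_i(x)$, $v\in E_j(x)$. The \emph{finest} dominated splitting is the one that cannot be refined. We call $H$ \emph{volume hyperbolic} if its finest dominated splitting has $k\geq 2$, and some positive iterate of $f$ uniformly contracts volume in $E_1$ and uniformly expands volume in $E_k$.

The next corollary answers a question of \cite{ABD}. When $\dim E_k=1$ it gives back the main theorem of \cite{PS}.

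\begin{cor}
For generic $f$, every bi-Lyapunov stable homoclinic class, and hence every homoclinic class with nonempty interior, is volume hyperbolic.
\end{cor}

\begin{proof}
The class is $M$, so a3) applies.
\end{proof}

The last corollary concerns all the diffeomorphisms of an open set.

\begin{cor}
Let $\U\subset\Diff$ and $U\subset M$ be nonempty open sets. If $U\subset\CR(g)$ for every $g$ in a dense subset of $\U$, then $\CR(g)=M$ for every $g\in\U$.
\end{cor}

\begin{proof}
For each $x\in M$ the condition $x\in\CR(g)$ is closed in $g$. Hence $U\subset\CR(g)$ for all $g\in\U$. By Corollary \ref{cor1} we have $\CR(g)=M$ on a dense subset of $\U$, and so on all of $\U$.
\end{proof}

We do not address the separate problem of whether a generic transitive diffeomorphism is robustly transitive; see \cite{CP} for recent progress on it.

\subsection{Idea of the proof}

If $\overline{W^s(P)}=\overline{W^u(Q)}$ for a generic diffeomorphism, then the same equality holds for a dense set of nearby diffeomorphisms. We use this to drag the invariant manifolds along an arc that ends in any prescribed open set. Since $d\geq3$, the arc can be chosen disjoint from a large number of its iterates. We cut it into very short steps.

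Hayashi's connecting lemma moves $W^s(P)$ one step along the arc, by a perturbation placed on a forward iterate of the arc. The perturbation takes up much more room than the step it produces, so it cannot simply be repeated. But the ratio between the two is bounded. By using $m$ different forward iterates we make $m$ steps, where $m$ is large compared with this ratio.

At that point the equality of the closures tells us that $W^u(Q)$ has followed $W^s(P)$. We now move $W^u(Q)$ by $m$ further steps, with perturbations placed on \emph{backward} iterates of the arc. This takes us past the supports of the first $m$ perturbations. The forward iterates are free again, $W^s(P)$ has followed $W^u(Q)$, and we start over. All the supports are disjoint, so the $C^1$ size of the total perturbation does not grow with the number of steps.

Alternating stable and unstable moves is reminiscent of the accessibility argument of \cite{ABD}, which rests on \cite{DW}, although there are no invariant foliations here. The persistence of the hypothesis under perturbation is also a key point in \cite{PS} and \cite{Po}.

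\section{Preliminary results}

We begin with the known generic properties. They are needed only for the corollaries and for passing from Theorem \ref{manifolds} to Theorem \ref{main}.

\begin{teo}\label{generic}
A generic $f\in\Diff$ has the following properties.
\begin{itemize}
\item[a1)] $\Omega(f)=\CR(f)$, and if this set has nonempty interior then so does some homoclinic class \cite[Corollaires 1.2 and 1.11]{BC}.
\item[a2)] Homoclinic classes with nonempty interior are bi-Lyapunov stable \cite{ABD} (see also \cite[Theorem 2]{PS}).
\item[a3)] If $M$ is a homoclinic class, then $f$ is topologically mixing \cite{BC,AC}. Moreover $M$, being an isolated class, is volume hyperbolic (\cite{BDP}, see \cite[Chapter 10]{BDV}).
\item[a4)] If $d=2$, every bi-Lyapunov stable homoclinic class is equal to $M$ \cite{Po}.
\end{itemize}
\end{teo}

Let $P$ and $Q$ be hyperbolic periodic orbits of some diffeomorphism. They have open neighborhoods $O_P$ and $O_Q$, and the diffeomorphism has an open neighborhood $\U$, with the following property. For $g\in\U$, the only orbit of $g$ contained in $O_P$ is a hyperbolic periodic orbit $P_g$, which has constant period and depends continuously on $g$. The same holds for $O_Q$ and an orbit $Q_g$. We call $\U$, together with $O_P$ and $O_Q$, a \emph{continuation domain}.

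Compact parts of invariant manifolds depend continuously on $g$. So, for any open set $V\subset M$, the conditions $W^s(P_g)\cap V\neq\emptyset$ and $W^u(Q_g)\cap V\neq\emptyset$ are open in $g$.

Fix a distance on the manifold of $1$-jets of maps from $M$ to $M$. Define the distance between two diffeomorphisms as the maximum, over $x\in M$, of the distance between their $1$-jets at $x$. This induces the $C^1$ topology. We write $\U_\eps(f)$ for the open ball of radius $\eps$ around $f$ in $\Diff$. These balls are stable under gluing: if $g_1,g_2\in\U_\eps(f)$, and a diffeomorphism $g$ coincides near each point with $g_1$ or with $g_2$, then $g\in\U_\eps(f)$.

Our main tool is the connecting lemma of Hayashi \cite{Ha} (see also \cite{WX}), in the form that Bonatti and Crovisier extracted from Arnaud's proof \cite{Ar}. They fix a tiling of $(-3,3)^d$ by closed cubes, one of which is the \emph{central tile} $[-1,1]^d$. A \emph{tiled cube} of a chart is a set whose image in the chart is obtained from $(-3,3)^d$ by a homothety and a translation. It carries the corresponding tiling.

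\begin{teo}[{\cite[Section 2, Th\'eor\`eme 2.1]{BC}}]\label{boxes}
Given $f\in\Diff$ and a neighborhood $\mathcal V$ of $f$, there is $N\geq1$ such that every point of $M$ lies in a chart with the following property. Let $C$ be a tiled cube of the chart which is disjoint from $f(C),\dots,f^N(C)$. Let $(u_1,v_1),\dots,(u_\ell,v_\ell)$ be pairs of points of $C$ such that, for each $i$, the points $u_i$ and $v_i$ lie in a common tile. Then there are $\tilde f\in\mathcal V$, equal to $f$ outside $\bigcup_{k=0}^{N-1}f^k(C)$, and integers $1=n_0<n_1<\dots<n_{r+1}=\ell+1$ such that
\[
\tilde f^N(u_{n_s})=f^N(v_{n_{s+1}-1})\qquad\text{for }0\leq s\leq r.
\]
\end{teo}

The conclusion does not involve the way orbits return to $C$. It can therefore be applied, with the same constants, to a diffeomorphism that has already been perturbed elsewhere. We record this in terms of balls; $B(z,\delta)$ is the open ball and $\overline B(z,\delta)$ the closed one.

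\begin{lema}\label{connect}
Given $f\in\Diff$ and $\eps>0$, there are $N\geq1$, $\rho>1$ and $\delta_0>0$ with the following property. Let $z\in M$, $0<\delta<\delta_0$ and $B=\overline B(z,\rho\delta)$. Assume that $B,f(B),\dots,f^N(B)$ are pairwise disjoint, and put $S=\bigcup_{k=0}^{N-1}f^k(B)$. Let $g\in\U_\eps(f)$ be equal to $f$ on $S$. Let $a,b\notin S$ be such that the forward $g$-orbit of $a$ and the backward $g$-orbit of $b$ both meet $B(z,\delta)$.

Then there is a diffeomorphism $\phi$, equal to the identity outside $S$ and preserving each $f^k(B)$, $0\leq k<N$, such that $g\circ\phi\in\U_\eps(f)$ and $b$ lies on the forward orbit of $a$ under $g\circ\phi$.
\end{lema}

\begin{proof}
Apply Theorem \ref{boxes} with $\mathcal V=\U_\eps(f)$. Cover $M$ by finitely many compact sets, each inside one of the charts it provides. Near these sets the charts are uniformly bi-Lipschitz. So there are $\rho$ and $\delta_0$ such that, for all $z$ and all $\delta<\delta_0$, the ball $B(z,\delta)$ lies in the central tile of a tiled cube $C$ with $\overline C\subset B(z,\rho\delta)$. Put $\Delta=\bigcup_{k=0}^{N-1}f^k(C)$.

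Take $u,v\in B(z,\delta)$ on the forward orbit of $a$ and on the backward orbit of $b$, respectively. Consider the finite sequence
\[
a,\ g(a),\ \dots,\ u,\ g(v),\ g^2(v),\ \dots,\ b.
\]
Let $u_1,\dots,u_\ell$ be its terms that lie in $C$, in order. Put $v_i=u_i$, except at the place where the sequence jumps, where $(u_i,v_i)=(u,v)$.

Since $g=f$ on $\Delta$ and $a,b\notin\Delta$, the sequence can enter $\Delta$ only through $C$, and each $u_i$ is followed by $f(v_i),\dots,f^N(v_i)$. The pieces from $a$ to $u_1$, from $f^N(v_i)$ to $u_{i+1}$, and from $f^N(v_\ell)$ to $b$ are thus segments of $g$-orbits. Apart from their last points, they avoid $\Delta$.

Let $\tilde f$ and $n_0,\dots,n_{r+1}$ be given by Theorem \ref{boxes}, and put $\phi=f^{-1}\circ\tilde f$. It is the identity outside $\Delta$. The components $f^k(C)$ of $\Delta$ have disjoint closures and $\phi$ fixes their boundaries, so $\phi$ preserves each of them. Hence it preserves each $f^k(B)$.

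The diffeomorphism $g'=g\circ\phi$ equals $\tilde f$ on the interior of $S$ and equals $g$ outside $\overline\Delta$. These two open sets cover $M$, so $g'\in\U_\eps(f)$. The pieces of orbit listed above are also pieces of $g'$-orbits, and $(g')^N=\tilde f^N$ on $C$. So the $g'$-orbit of $a$ passes successively through $u_{n_0},\dots,u_{n_r}$, then through $f^N(v_\ell)$, and reaches $b$.
\end{proof}

\section{Proof of the main theorem}

We need two elementary lemmas. The first will let us return to a dense, conjugacy invariant set of diffeomorphisms without changing the map in the region where we are working.

\begin{lema}\label{conjugate}
Let $g\in\Diff$, and let $K$ be a compact set such that $K,g(K),\dots,g^L(K)$ are pairwise disjoint. If $h_\nu\to g$ in $\Diff$, then for large $\nu$ there are $\psi_\nu\in\Diff$, converging to the identity, such that
\[
\psi_\nu^{-1}\circ h_\nu\circ\psi_\nu=g\quad\text{on }K\cup g(K)\cup\dots\cup g^{L-1}(K).
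\]
\end{lema}

\begin{proof}
For $0\leq k\leq L$, the maps $\psi_{\nu,k}=h_\nu^k\circ g^{-k}$ converge to the identity in the $C^1$ topology. Take smooth functions $\chi_k\colon M\to[0,1]$ with disjoint supports such that $\chi_k=1$ on $g^k(K)$. For large $\nu$ define
\[
\psi_\nu(y)=\exp_y\Big(\sum_{k=0}^L\chi_k(y)\exp_y^{-1}\big(\psi_{\nu,k}(y)\big)\Big).
\]
These maps converge to the identity in the $C^1$ topology, so they are eventually diffeomorphisms. If $y\in g^k(K)$ with $k<L$, then
\[
h_\nu(\psi_\nu(y))=h_\nu^{k+1}(g^{-k}(y))=\psi_{\nu,k+1}(g(y))=\psi_\nu(g(y)).\qedhere
\]
\end{proof}

The second lemma is the only place where $d\geq3$ is used.

\begin{lema}\label{arc}
Let $d\geq3$, and let $f$ be a $C^\infty$ diffeomorphism with finitely many periodic points of period at most $L$. Let $x_0$ be a nonperiodic point and $V$ a nonempty open set. Then there is a smooth embedding $\sigma\colon[0,1]\to M$ with $\sigma(0)=x_0$ and $\sigma(1)\in V$, whose image is disjoint from its first $L$ iterates.
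\end{lema}

\begin{proof}
Join $x_0$ to a point of $V$ by a smooth embedded arc $\sigma_0$ that avoids the periodic points of period at most $L$. By compactness there is $\eta\in(0,1)$ such that every arc $\sigma$ close enough to $\sigma_0$ satisfies
\begin{equation}\label{eq:arc}
f^k(\sigma(s))\neq\sigma(t)\qquad\text{for }1\leq k\leq L
\end{equation}
whenever $|s-t|\leq\eta$.

Choose smooth functions $\beta_1,\dots,\beta_r$ on $[0,1]$ that vanish at $0$, have supports of diameter less than $\eta$, and have no common zero in $[\eta,1]$. Choose linear isomorphisms $A(t)\colon\R^d\to T_{\sigma_0(t)}M$ depending smoothly on $t$. For small $w=(w_1,\dots,w_r)\in(\R^d)^r$ put
\[
\sigma_w(t)=\exp_{\sigma_0(t)}\Big(A(t)\sum_{\alpha=1}^r\beta_\alpha(t)w_\alpha\Big).
\]
This is an embedded arc from $x_0$ to a point of $V$.

If $|s-t|>\eta$, some $\beta_\alpha$ is nonzero at $\max(s,t)$ and zero at $\min(s,t)$. Varying $w_\alpha$ then moves one of the points $\sigma_w(s)$, $\sigma_w(t)$ in all directions and fixes the other. Hence, on the region $|s-t|>\eta$, each map
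\[
(w,s,t)\mapsto\big(f^k(\sigma_w(s)),\sigma_w(t)\big)
\]
is transverse to the diagonal of $M\times M$. The preimage of the diagonal has dimension $rd+2-d<rd$, so its projection to the space of parameters $w$ has measure zero. For almost every small $w$, the arc $\sigma_w$ therefore satisfies \eqref{eq:arc} for all $s$ and $t$.
\end{proof}

We come to the central step.

\begin{prop}\label{key}
Let $d\geq3$ and let $\U$ be a continuation domain. Assume that
\[
\D=\big\{g\in\U:\ \overline{W^s(P_g)}=\overline{W^u(Q_g)}\big\}
\]
is dense in $\U$. Then $W^s(P_g)$ is dense in $M$ for every $g$ in a residual subset of $\U$.
\end{prop}

\begin{proof}
Fix a nonempty open set $V\subset M$. The set of $g\in\U$ such that $W^s(P_g)$ meets $V$ is open. Since $M$ has a countable basis, it is enough to prove that this set is dense in $\U$.

Smooth Kupka--Smale diffeomorphisms are dense in $\Diff$. So let $f\in\U$ be one of them, and let $\eps>0$ be such that $\U_\eps(f)\subset\U$. We must find an element of $\U_\eps(f)$ for which the stable manifold of the continuation of $P$ meets $V$.

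\medskip
\noindent\emph{Step 1: the arc and its tower.}
Let $N,\rho,\delta_0$ be given by Lemma \ref{connect} for $f$ and $\eps$. Fix an integer $m$ larger than $8\rho$ and than the periods of $P_f$ and $Q_f$. Put
\[
T=m(N+1).
\]

The orbit $P_f$ is not a source. Otherwise $P_h$ would be a source for some $h\in\D$, and then $W^u(Q_h)\subset \overline{W^s(P_h)}=P_h$. This would give $Q_h=P_h$ and $W^u(P_h)=P_h$, which is impossible for a source. So we can choose $x_0\in W^s(P_f)\setminus P_f$, and this point is not periodic.

Let $\sigma$ be the arc from $x_0$ to $V$ given by Lemma \ref{arc} with $L=2T$. Its image has a compact neighborhood $D$ such that the \emph{levels}
\[
D_k=f^k(D),\qquad -T\leq k\leq T,
\]
are pairwise disjoint. Put $\Tw=\bigcup_{k=-T}^{T-1}D_k$. We say that $g$ is \emph{admissible} if $g\in\U_\eps(f)$ and $g(D_k)=D_{k+1}$ for $-T\leq k<T$. Admissible diffeomorphisms have two properties.
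\begin{itemize}
\item[(A)] If $g$ is admissible, then $P_g$ and $Q_g$ are disjoint from $\Tw$.
\item[(B)] Every admissible $g$ is a limit of admissible diffeomorphisms that belong to $\D$ and are equal to $g$ on $\Tw$.
\end{itemize}
Property (A) holds because an orbit that meets one level meets all $2T+1$ of them.

For (B), take $h_\nu\in\D$ converging to $g$, and apply Lemma \ref{conjugate} with $K=D_{-T}$ and $L=2T$. The diffeomorphisms $h'_\nu=\psi_\nu^{-1}\circ h_\nu\circ\psi_\nu$ converge to $g$ and equal $g$ on $\Tw$, so they are admissible for large $\nu$. Also, for large $\nu$ the orbits $\psi_\nu^{-1}(P_{h_\nu})$ and $\psi_\nu^{-1}(Q_{h_\nu})$ lie in $O_P$ and $O_Q$, so they are $P_{h'_\nu}$ and $Q_{h'_\nu}$. A conjugacy carries invariant manifolds to invariant manifolds, and thus $h'_\nu\in\D$.

\medskip
\noindent\emph{Step 2: the supports of the perturbations.}
Let $n$ be a large integer. Put $x_i=\sigma(i/n)$ for $0\leq i\leq n$, and $\gamma_j=f^j\circ\sigma$ for $|j|\leq T$. Write each $i\in\{1,\dots,n\}$ as $i=qm+l$ with $q\geq0$ and $1\leq l\leq m$, and define
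\[
j_i=\begin{cases}
(m-l)(N+1)+1 & \text{if $q$ is even,}\\
-(m-l+1)(N+1) & \text{if $q$ is odd,}
\end{cases}
\qquad J_i=\{j_i,\dots,j_i+N\}.
\]
The $2m$ possible blocks $J_i$ partition $\{-T,\dots,T\}\setminus\{0\}$. As $i$ increases, we first run through the $m$ positive blocks, from the farthest from $0$ to the nearest. We then run through the $m$ negative blocks, again from the farthest to the nearest, and the pattern repeats. Set
\[
z_i=f^{j_i}(x_i),\qquad \delta_i=\frac2n\,\big\|\gamma_{j_i}'(i/n)\big\|,
\]
\[
B_i=\overline B(z_i,\rho\delta_i),\qquad S_i=\bigcup_{k=0}^{N-1}f^k(B_i).
\]
We claim that, if $n$ is large enough, the following hold for $1\leq i\leq n$.
\begin{itemize}
\item[(a)] $\delta_i<\delta_0$, $B_i\subset D_{j_i}$ and $f^{j_i}(x_{i-1})\in B(z_i,\delta_i)$. In particular, $B_i,\dots,f^N(B_i)$ are pairwise disjoint and $S_i\subset\Tw\setminus D_0$.
\item[(b)] $S_i\cap S_{i'}=\emptyset$ for $i'\neq i$.
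\item[(c)] If $i'<i$, $x\in\{x_{i-1},x_i\}$, and $k$ is an integer between $0$ and $j_i$ (both included), then $f^k(x)\notin S_{i'}$.
\end{itemize}

The finitely many curves $\gamma_j$ are smooth embeddings of $[0,1]$ and do not depend on $n$. So
\[
\frac{\dist(\gamma_j(s),\gamma_j(t))}{|s-t|\,\|\gamma_j'(t)\|}\longrightarrow1
\]
uniformly as $|s-t|\to0$, and $\dist(\gamma_j(s),\gamma_j(t))$ is bounded away from zero when $|s-t|$ is. As $D_j$ is a neighborhood of the image of $\gamma_j$, this gives (a) for large $n$. It also shows that, for large $n$,
\[
|s-t|\geq\frac mn\quad\Longrightarrow\quad\dist(\gamma_j(s),\gamma_j(t))\geq\frac m{2n}\|\gamma_j'(t)\|.
\]
Since $m>8\rho$, we obtain, for $1\leq i\leq n$ and $0\leq p\leq n$,
\begin{equation}\label{eq:far}
|p-i|\geq m\quad\Longrightarrow\quad\dist\big(f^{j_i}(x_p),z_i\big)\geq\frac m4\,\delta_i>2\rho\delta_i .
\end{equation}

We prove (b). If $j_i\neq j_{i'}$, then $S_i$ and $S_{i'}$ lie in different levels. If $j_i=j_{i'}$, then $|i-i'|\geq2m$, and \eqref{eq:far} gives $\dist(z_i,z_{i'})>2\rho\max(\delta_i,\delta_{i'})$. So $B_i$ and $B_{i'}$ are disjoint subsets of the same level, and (b) follows.

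To prove (c), suppose that $f^k(x)\in S_{i'}$. Since $f^k(x)\in D_k$, we have $k\in J_{i'}$ and $f^{j_{i'}}(x)\in B_{i'}$. Thus $J_{i'}$ lies on the same side of $0$ as $J_i$, and it is not farther from $0$ than $J_i$. Writing $i'=q'm+l'$, this means that $q'\equiv q \pmod 2$ and $l'\geq l$. As $i'<i$, it follows that $q'\leq q-2$, and so
\[
i-i'\geq2m-(m-1)=m+1 .
\]
Both $i-1$ and $i$ therefore differ from $i'$ by at least $m$. Now \eqref{eq:far}, applied to the index $i'$, contradicts $f^{j_{i'}}(x)\in B_{i'}$. This proves the claim, and we fix such an $n$.

\medskip
\noindent\emph{Step 3: moving along the arc.}
We construct admissible diffeomorphisms $g_0,\dots,g_n$ such that
\begin{itemize}
\item[(i)] $g_i=f$ on $\Tw\setminus(S_1\cup\dots\cup S_i)$;
\item[(ii)] $x_i\in W^s(P_{g_i})\cup W^u(Q_{g_i})$.
\end{itemize}
We start with $g_0=f$. Let $1\leq i\leq n$, and suppose that $g=g_{i-1}$ has been constructed. By (i) and (c),
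\begin{equation}\label{eq:orbits}
g^{j_i}(x_{i-1})=f^{j_i}(x_{i-1})\qquad\text{and}\qquad g^{j_i}(x_i)=z_i,
\end{equation}
and both orbit segments lie in the levels. By (a) and (ii), the invariant set $W^s(P_g)\cup W^u(Q_g)$ meets $B(z_i,\delta_i)$. This is an open condition. So (B) provides an admissible $h\in\D$, equal to $g$ on $\Tw$, such that $W^s(P_h)\cup W^u(Q_h)$ meets $B(z_i,\delta_i)$.

Since $h\in\D$, the two manifolds have the same closure. Hence \emph{both} $W^s(P_h)$ and $W^u(Q_h)$ meet the open ball $B(z_i,\delta_i)$. Moreover:
\begin{itemize}
\item $h=f$ on $S_i$, by (i) and (b);
\item $h^{j_i}(x_i)=z_i$, by \eqref{eq:orbits}, and $x_i\notin S_i$, by (a);
\item $P_h$ and $Q_h$ are disjoint from the compact set $S_i$, by (A).
\end{itemize}
We now choose two points $a,b\notin S_i$.

If $j_i>0$, let $a=x_i$. Let $b$ be a forward $h$-iterate of a point of $W^s(P_h)\cap B(z_i,\delta_i)$, taken so far along the orbit that $h^k(b)\notin S_i$ for all $k\geq0$.

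If $j_i<0$, let $b=x_i$. Let $a$ be a backward $h$-iterate of a point of $W^u(Q_h)\cap B(z_i,\delta_i)$, taken so far along the orbit that $h^{-k}(a)\notin S_i$ for all $k\geq0$.

In both cases the forward $h$-orbit of $a$ and the backward $h$-orbit of $b$ meet $B(z_i,\delta_i)$. Lemma \ref{connect} gives $g_i=h\circ\phi\in\U_\eps(f)$ such that $b$ is on the forward $g_i$-orbit of $a$.

The map $\phi$ is the identity outside $S_i$ and preserves each level. So $g_i$ is admissible and satisfies (i), and we have $P_{g_i}=P_h$ and $Q_{g_i}=Q_h$. If $j_i>0$, the forward orbit of $b$ is the same for $g_i$ as for $h$, and so $x_i\in W^s(P_{g_i})$. If $j_i<0$, the backward orbit of $a$ is the same for $g_i$ as for $h$, and so $x_i\in W^u(Q_{g_i})$. This proves (ii) and completes the induction.

\medskip
Finally, $x_n=\sigma(1)\in V$, so $W^s(P_{g_n})\cup W^u(Q_{g_n})$ meets $V$. The same is true for any $h\in\D\cap\U_\eps(f)$ close enough to $g_n$. For such an $h$ the two manifolds have the same closure, and so $W^s(P_h)$ meets $V$.
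\end{proof}

It remains to make a standard Baire argument.

\begin{proof}[Proof of Theorem \ref{manifolds}]
Let $\U$ be a continuation domain. The maps $g\mapsto\overline{W^s(P_g)}$ and $g\mapsto\overline{W^u(Q_g)}$ are lower semicontinuous for the Hausdorff topology. Hence both are continuous at each point of a residual set $\mathcal C\subset\U$.

The elements of $\mathcal C$ at which these two maps take different values form a relatively open subset of $\mathcal C$. Write it as $\mathcal C\cap\mathcal O$ with $\mathcal O\subset\U$ open, and put $\U'=\U\setminus\overline{\mathcal O}$. The two maps agree on $\mathcal C\cap\U'$, which is dense in $\U'$. By Proposition \ref{key} there is a residual set $\mathcal G\subset\U'$ on which $\overline{W^s(P_g)}=M$.

Since $\mathcal O\cup\U'$ is open and dense in $\U$, the set
\[
\mathcal R_{\U}=(\mathcal C\cap\mathcal O)\cup\mathcal G
\]
is residual in $\U$. If $g\in\mathcal R_{\U}$ and $\overline{W^s(P_g)}=\overline{W^u(Q_g)}$, then $g\in\mathcal G$, so this set is $M$.

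We may take $\U$ in a countable basis of $\Diff$, and take $O_P$ and $O_Q$ among the finite unions of elements of a countable basis of $M$. So countably many continuation domains account for every diffeomorphism and every pair of its hyperbolic periodic orbits. The theorem holds outside the union of the corresponding meager sets $\U\setminus\mathcal R_{\U}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be the homoclinic class of a hyperbolic periodic orbit $P$, and assume that it is bi-Lyapunov stable. A point of $W^u(P)$ has backward iterates arbitrarily close to $H$. By Lyapunov stability it lies in every neighborhood of $H$, and hence in $H$. In the same way $W^s(P)\subset H$. By definition $H$ is contained in the closure of each of these manifolds, so
\[
H=\overline{W^s(P)}=\overline{W^u(P)}.
\]
If $d\geq3$, Theorem \ref{manifolds} with $Q=P$ gives $H=M$. If $d=2$, the result is a4). If $d=1$, then $P$ is a sink or a source and the equality above cannot hold, so there is no such class. The assertion about classes with interior follows from a2).
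\end{proof}

\end{document}
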